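\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}

\def\k{\mathbb{K}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\F{\overline{\mathbb{F}}}
\def\f{\mathbf{f}}
\def\n{\mathfrak{n}}
\def\bi{{\boldsymbol{i}}}
\def\bj{{\boldsymbol{j}}}
\def\NH{N\!H}
\def\eps{\varepsilon}
\def\DIM{\operatorname{Dim}}
\def\CH{\operatorname{Ch}}
\def\END{\operatorname{End}}
\def\Fr{\mathrm{Fr}}

\begin{document}

\title[Affinizations of real modules]{Affinizations of real modules over
Khovanov-Lauda-Rouquier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
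We prove that an irreducible module over a Khovanov-Lauda-Rouquier algebra is
real and admits an {\em affinization} if and only if all of its induction
powers are irreducible. The Cartan datum and the parameters are arbitrary, and
the ground field is algebraically closed of any characteristic. The
affinization is obtained from a limit of iterated self-extensions, which
generalizes the root modules of finite type. We also characterize these modules
by an inequality on Newton polytopes. It follows that their labels in the
crystal $B(\infty)$ and their characters are independent of the field and of
the parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=\bigoplus_{\alpha\in Q^+}H_\alpha$ be a {\em Khovanov-Lauda-Rouquier
algebra} (KLR for short) over an algebraically closed field $\k$
\cite{KL1,KL2,R}. It depends on a symmetrizable Cartan datum and on certain
polynomials $Q_{i,j}(u,v)$, the {\em parameters}. Under the induction product
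$\circ$, its finite dimensional graded modules categorify the dual of
Lusztig's algebra $\f$, and the irreducible ones are labelled by the crystal
$B(\infty)$ \cite{LV}. An irreducible module $L$ is {\em real} if $L\circ L$
is irreducible.

Most of what is known about real modules is proved with $R$-matrices, and
$R$-matrices are constructed from {\em affinizations}. An affinization of $L$
is a graded flat deformation $\widehat L$ over $\k[z]$ on which the polynomial
generators of $H_\alpha$ become invertible once $z$ is inverted. When every
$Q_{i,j}$ is a polynomial in $u-v$, Kang, Kashiwara and Kim \cite{KKK} obtained
one by translating these generators by $z$. This underlies the work of Kang,
Kashiwara, Kim and Oh on heads and socles \cite{KKKO1} and on cluster algebras
\cite{KKKO2}. For other parameters, and in particular for non-symmetric Cartan
matrices, there is in general no translation, and some irreducible modules have
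no affinization; see Example~\ref{noaff}.

Kashiwara and Park \cite{KP} showed that the theory of $R$-matrices extends to
all KLR algebras provided that affinizations exist. Real modules which have one
are called {\em affreal}. The problem of existence is pointed out in the
introduction of \cite{KKOP3} as a main difficulty of the non-symmetric theory.
It has been solved for particular families, notably the determinantial modules
\cite[Theorem 3.26]{KKOP2}. In general results it is still carried as a
separate hypothesis; see \cite{Mu,O} for recent examples.

The purpose of this article is to determine the affreal modules. We prove in
Theorem~\ref{main} that, for every KLR algebra and every irreducible module $L$,
$$
L\text{ is affreal}\quad\Longleftrightarrow\quad
L^{\circ n}\text{ is irreducible for all }n\geq 1.
$$
The implication from left to right is known. Both properties turn out to be
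equivalent to an explicit inequality, which depends only on the label of $L$ in
$B(\infty)$. As a result the character of an affreal module is independent of
$\k$ and of the parameters (Corollary~\ref{indep}), although this fails for
general irreducible modules \cite{Wi}. We do not prove that irreducibility of
$L\circ L$ alone forces that of the higher powers. By our theorem, that
statement is equivalent to the assertion that every real module is affreal.

The starting point is the construction of {\em root modules} by Brundan,
Kleshchev and McNamara \cite{BKM}. For a cuspidal module in finite type, they
form the inverse limit of its iterated self-extensions and show that the
endomorphism algebra of the limit is $\k[x]$. We form the same limit
$\Delta(L)$ for any $L$ with irreducible powers. Its endomorphism algebra
$E(L)$ is commutative, and our affinization is
$$
\widehat L=\Delta(L)\otimes_{E(L)}\k[z]
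$$
for a suitable homomorphism $E(L)\to\k[z]$. The work lies in showing that
$E(L)$ is large enough. In \cite{BKM} this comes from the vanishing of
$\operatorname{Ext}^2(L,L)$, which is not available here.

Instead we reduce to $\k=\F_p$. There the ungraded $H$-modules whose
eigenvalues are suitable roots of unity are governed by a second KLR algebra,
which has translations and a cyclic group of symmetries of order $m$. Using
Lusztig's quantum Frobenius, we find an invariant module which degenerates to
$L^{\circ m}$. Then we use unique factorization in the Grothendieck ring to
find a factor which degenerates to $L$. Degenerations are controlled throughout
by Theorem~\ref{lead}: for {\em every} monomial order, an irreducible module is
determined by the leading term of its character.

Several ingredients have precedents. For the lexicographic order,
Theorem~\ref{lead} is the theory of extremal words \cite{KL1,Kl}, and its
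Corollary~\ref{contain} is an analogue of the valuative independence of theta
functions \cite{CMMM}. Our inequality is modelled on the vanishing of the
$F$-invariant of a cluster monomial \cite{C}. The second KLR algebra is a form
of Webster's unfurling \cite{We}; invariant modules are studied from another
point of view in \cite{M}. The commuting family in \S\ref{ssroot} is a monoidal
version of Bongartz completion; compare \cite{KK,S}.

\vspace{2mm}
\noindent
{\em Conventions.}
Modules are graded unless we call them {\em ungraded}, and ungraded modules are
always finite dimensional. We write $q$ for the degree shift and $\DIM$ for
graded dimension. Isomorphisms are understood up to degree shift, and
irreducible modules are normalized to be self-dual when degrees matter.
Inequalities between polynomials are meant coefficientwise.

\section{KLR algebras}

In this section we fix notation and state the known results that we use.

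\subsection{Categorification}
Fix a Cartan datum with finite index set $I$, simple roots $\alpha_i$ and form
$\alpha\cdot\beta$. Put $d_i:=\alpha_i\cdot\alpha_i/2$,
$c_{i,j}:=\alpha_i\cdot\alpha_j/d_i$ and $Q^+:=\bigoplus_i\N\alpha_i$. For
$i\neq j$ let $Q_{i,j}(u,v)=Q_{j,i}(v,u)\in\k[u,v]$ be homogeneous of degree
$-2\alpha_i\cdot\alpha_j$, where $\deg u=2d_i$ and $\deg v=2d_j$. The
coefficient $t_{i,j}$ of $u^{-c_{i,j}}$ is required to be non-zero.

For $\alpha\in Q^+$ of height $n$, the algebra $H_\alpha$ of \cite{KL2,R} has
generators $x_1,\dots,x_n$, $\tau_1,\dots,\tau_{n-1}$ and idempotents $1_\nu$
for the words $\nu$ of weight $\alpha$. For any choice of reduced expressions,
the elements $\tau_w x_1^{k_1}\cdots x_n^{k_n}1_\nu$ form a basis. The algebra
is free of finite rank over its center, which contains
$$
\mathbf{p}:=x_1\cdots x_n.
$$
The duality $\circledast$ fixes irreducible modules and satisfies
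$(U\circ V)^\circledast\cong V^\circledast\circ U^\circledast$
\cite[Theorem 2.2]{LV}. Reversing words defines an automorphism of $H_\alpha$
which reverses induction products. We refer to it as {\em left-right symmetry}.

For a sequence $\bi=(i_1,\dots,i_r)$ in $I$ and $b\in\N^r$, let $1_b$ be the
idempotent of the word $i_1^{b_1}\cdots i_r^{b_r}$. Set
$$
\theta^{(b)}:=\theta_{i_1}^{(b_1)}\cdots\theta_{i_r}^{(b_r)},\qquad
[b]^!:=[b_1]^!_{i_1}\cdots[b_r]^!_{i_r},
$$
where $\theta_i^{(k)}$ are the divided powers in the $\Z[q,q^{-1}]$-form $\f$
of Lusztig's algebra \cite{L}. Let $\NH_b\subseteq 1_bH_\alpha1_b$ be the tensor
product of the nil Hecke algebras on the $r$ blocks of the word. It is a matrix
algebra of size $b_1!\cdots b_r!$ over the polynomials that are symmetric in
each block.

\begin{Theorem}[Khovanov-Lauda]\label{cat}
Each finite dimensional $H_\alpha$-module $V$ defines a linear functional $[V]$
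on $\f_\alpha$, with $[V](\theta^{(b)})=\DIM 1_bV/[b]^!$. The functionals of
the irreducible modules form a basis of the dual of $\f_\alpha$.
\end{Theorem}

\begin{proof}
See \cite[\S3]{KL1} and \cite[Theorem 8]{KL2}.
\end{proof}

At $q=1$ we get a basis of the graded dual of $U(\n)$, where $\n$ is the
complex Lie algebra with generators $\theta_i$ and the Serre relations. By the
PBW theorem this dual is a polynomial ring. Its product corresponds to $\circ$.

Let $L(i)$ be the one-dimensional $H_{\alpha_i}$-module. For irreducible $S$,
let $\eps=\eps_i(S)$ be maximal such that some word of $S$ begins with
$i^\eps$. By \cite[\S3.2]{KL1}, the restriction of $S$ to
$H_{\eps\alpha_i}\otimes H_{\alpha-\eps\alpha_i}$ is
$L(i)^{\circ\eps}\boxtimes S'$ for an irreducible module
$S'=\tilde e_i^{\max}S$ with $\eps_i(S')=0$, and $S$ is the head of
$L(i)^{\circ\eps}\circ S'$. The resulting crystal is $B(\infty)$ \cite{LV}.

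\subsection{Affinizations}
Following \cite{KP}, an {\em affinization} of an irreducible $H_\alpha$-module
$L$ is a module $\widehat L$ with an endomorphism $z$ of positive degree such
that
\begin{itemize}
\item $\widehat L$ is free of finite rank over $\k[z]$, and
$\widehat L/z\widehat L\cong L$;
\item for each $i\in I$, the central element
$\sum_\nu\big(\prod_{\nu_k=i}x_k\big)1_\nu$ is non-zero on $\widehat L$.
\end{itemize}
The second condition holds if $\mathbf{p}\widehat L\neq0$. We say that $U$ and
$V$ {\em commute} if $U\circ V\cong V\circ U$.

\begin{Theorem}\label{rmat}
Let $A$ be affreal and $S$ be irreducible.
\begin{itemize}
\item[(1)] The head $S\nabla A$ of $S\circ A$ is irreducible, and so is the
image of every non-zero homomorphism $S\circ A\to A\circ S$.
\item[(2)] Each $A^{\circ n}$ is affreal, and $S\nabla A^{\circ n}$ commutes
with $A$ for $n\gg0$.
\end{itemize}
\end{Theorem}

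\begin{proof}
See \cite[\S2]{KP} and \cite[\S3]{KKOP2}, which extend \cite{KKKO1,KKKO2} to
arbitrary KLR algebras.
\end{proof}

\begin{Example}\rm\label{noaff}
In type $\mathrm{A}_3^{(1)}$ take $Q_{0,1}=Q_{1,2}=Q_{2,3}=u-v$ and
$Q_{3,0}=u-tv$ with $t\neq0,1$. There is a two-dimensional irreducible module
with words $0132$ and $0312$. On any module with just these words we have
$\tau_1=\tau_3=0$. Writing $y_i$ for the polynomial generator attached to the
letter $i$, the quadratic relations give $y_0=y_1=y_2=y_3=ty_0$. So all $y_i$
vanish and there is no affinization.
\end{Example}

\subsection{Ungraded modules}
Let $X$ be an ungraded $H_\alpha$-module. Make $X\otimes\k[z,z^{-1}]$ into a
graded module, with $\deg z=1$, by letting a homogeneous element $h$ act as
$h\otimes z^{\deg h}$. Let $\widehat X$ be the submodule generated by
$X\otimes\k[z]$. As $H_\alpha$ is bounded below, $\widehat X$ is free over
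$\k[z]$ of rank $\dim X$. We call
$$
X_0:=\widehat X/z\widehat X
$$
the {\em degeneration} of $X$. It is a graded module with
$\dim1_\nu X_0=\dim1_\nu X$ for all $\nu$.

\begin{Lemma}\label{degsum}
Suppose that $X\neq0$ and that $\mathbf{p}$ is invertible on $X$. For any
irreducible module $A$ there are non-zero homogeneous homomorphisms
$$
\rho:A\circ X_0\to X_0\circ A,\qquad \rho':X_0\circ A\to A\circ X_0
$$
with $\deg\rho+\deg\rho'\geq0$.
\end{Lemma}

\begin{proof}
The intertwiners of \cite[\S1.3]{KKK} give homogeneous $\k[z]$-linear
homomorphisms in both directions between $A\circ\widehat X$ and
$\widehat X\circ A$. By \cite[\S1]{KP}, their composite acts on a word space of
$A\boxtimes\widehat X$ as the product of the $Q_{\nu_k,\nu_l}(x_k,x_l)$ with
$\nu_k\neq\nu_l$, where $k$ is a position in $A$ and $l$ is a position in
$\widehat X$. Here $x_k$ is nilpotent, and $x_l$ is invertible once $z$ is
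inverted. So both maps become isomorphisms on inverting $z$. Divide each by the
largest possible power of $z$, and let $\rho,\rho'$ be the reductions modulo
$z$. Before reduction the composite is an injective endomorphism of a module
that is bounded below, so its degree is non-negative.
\end{proof}

\section{Newton polytopes}

Next we attach a family of polytopes to each module. We show that those of the
irreducible modules do not depend on $\k$ or the parameters, and find the
constraint placed on them by irreducibility of powers.

\subsection{Leading points}
Let $\bi=(i_1,\dots,i_r)$ be any finite sequence in $I$. For a linear
functional $f$ on $\f_\alpha$, or on a specialization of it, set
$$
\CH_\bi f:=\sum_b f(\theta^{(b)})\,t^b,
$$
summing over the $b\in\N^r$ with $\sum_kb_k\alpha_{i_k}=\alpha$. Let $N_\bi(f)$
be the Newton polytope of this polynomial; it may be empty. For a module $V$ we
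write $\CH_\bi V$ and $N_\bi(V)$. Thus $N_\bi(V)$ is the convex hull of
$\{b\:|\:1_bV\neq0\}$, and we use this as the definition when $V$ is ungraded.
At $q=1$ the map $\CH_\bi$ is a ring homomorphism, so
$N_\bi(U\circ V)=N_\bi(U)+N_\bi(V)$.

By an {\em order} we mean a total order $\succ$ on $\Z^r$ compatible with
addition. The {\em leading point} of a non-empty lattice polytope is its
largest vertex.

\begin{Lemma}\label{convex}
For any order and any $b$, the algebra $1_bH_\alpha1_b$ is spanned by $\NH_b$
and the subspaces $1_bH_\alpha1_cH_\alpha1_b$ with $c\succ b$.
\end{Lemma}

\begin{proof}
For a position $s$ in the word $i_1^{b_1}\cdots i_r^{b_r}$, let
$k(s)\in\{1,\dots,r\}$ be the block containing it. Let $w$ be a permutation
which fixes the word but does not preserve every block. It suffices to find a
reduced expression of $w$ for which $\tau_w1_b$ factors through $1_c$ for some
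$c\succ b$. Put
$$
\phi^-(s):=\min\big(k(s),k(w(s))\big),\qquad
\phi^+(s):=\max\big(k(s),k(w(s))\big).
$$
Let $v^\pm$ be the permutation which sorts the positions by the value of
$\phi^\pm$, keeping ties in their original order. If $s<s'$ and $w(s)<w(s')$,
then $\phi^\pm(s)\leq\phi^\pm(s')$, so $v^\pm(s)<v^\pm(s')$. Thus every
inversion of $v^\pm$ is an inversion of $w$, and $w$ has a reduced expression
ending in one for $v^\pm$.

The letter in position $s$ is $i_{\phi^\pm(s)}$. Hence for this reduced
expression $\tau_w1_b$ factors through $1_{c^\pm}$, where $c^\pm_k$ is the
number of $s$ with $\phi^\pm(s)=k$. Clearly $c^++c^-=2b$. Also $c^-\neq b$,
because $\sum_s\phi^-(s)<\sum_sk(s)$. So one of $c^+$ and $c^-$ is larger than
$b$.
\end{proof}

\begin{Theorem}\label{lead}
Fix $\bi$ and an order. Let $X$ be an irreducible ungraded module such that
$N_\bi(X)$ has leading point $b$. Then $\dim1_bX=b_1!\cdots b_r!$. Moreover $X$
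is determined by $b$ together with the multiset of eigenvalues of the
polynomial generators on each of the $r$ blocks of $1_bX$. In particular, an
irreducible graded module $S$ is determined by its leading point, and the
leading coefficient of $\CH_\bi S$ is $1$.
\end{Theorem}

\begin{proof}
Let $\bar H$ be the quotient of $H_\alpha$ by the ideal generated by the $1_c$
with $c\succ b$. Then $X$ is an irreducible $\bar H$-module, so $1_bX$ is an
irreducible $1_b\bar H1_b$-module, and it determines $X$. By
Lemma~\ref{convex}, $1_b\bar H1_b$ is a quotient of $\NH_b$. The irreducible
$\NH_b$-modules have the stated dimension and are classified by their central
characters. Finally, an irreducible graded module is irreducible as an ungraded
module, and all of its eigenvalues are zero.
\end{proof}

\begin{Corollary}\label{contain}
Expand a functional $f$ in the basis of Theorem~\ref{cat}, either for generic
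$q$ or at $q=1$. If $[S]$ occurs, then $N_\bi(S)\subseteq N_\bi(f)$ for all
$\bi$. Every leading point of $N_\bi(f)$ is the leading point of such an
$N_\bi(S)$.
\end{Corollary}

\begin{proof}
For any order, the leading points of the non-empty $N_\bi(S)$ are distinct. So
the largest one cannot cancel, and it is the leading point of $N_\bi(f)$. If
some $N_\bi(S)$ were not contained in $N_\bi(f)$, this would fail for an order
refining a separating linear form.
\end{proof}

\begin{Corollary}\label{same}
Given two KLR algebras with the same Cartan datum, possibly over different
fields, there is a bijection $S\mapsto S^\dagger$ between their irreducible
modules such that $N_\bi(S)=N_\bi(S^\dagger)$ for all $\bi$.
\end{Corollary}

\begin{proof}
Fix $\alpha$, a sequence containing every word of weight $\alpha$ as a
subsequence, and an order. Expand each of the two bases in the other. By
Corollary~\ref{contain} they have the same leading points. If $S$ and
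$S^\dagger$ share a leading point then each occurs in the expansion of the
other, which gives both inclusions.
\end{proof}

\subsection{Sharp modules}
Define a skew-symmetric form on $\Z^r$ by
$$
\omega(b,c):=\sum_{k<l}(b_kc_l-b_lc_k)\,\alpha_{i_k}\cdot\alpha_{i_l},
$$
and multiply monomials by the rule $t^bt^c=q^{\omega(b,c)/2}t^{b+c}$. For
modules $U,V$ of weights $\beta,\gamma$, the Mackey theorem
\cite[Proposition 2.18]{KL1} gives
\begin{equation}\label{mult}
\CH_\bi(U\circ V)=q^{-\beta\cdot\gamma/2}\,(\CH_\bi U)(\CH_\bi V).
\end{equation}
Let $e_1,\dots,e_r$ be the standard basis of $\Z^r$, and put
$u_k:=\sum_{l\geq k,\,i_l=i_k}t^{e_l}$. Write $a^+(S)$ for the leading point of
$N_\bi(S)$ in the lexicographic order, and $a^-(S)$ for the leading point in
the lexicographic order read from the right.

\begin{Lemma}\label{string}
Let $S$ be irreducible with $N_\bi(S)\neq\varnothing$, and put $a:=a^+(S)$.
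Applying $\tilde e_{i_1}^{\max},\dots,\tilde e_{i_r}^{\max}$ in turn takes $S$
to the trivial module, and the $k$th step removes $a_k$ letters. Moreover
$$
\CH_\bi S\leq q^{h}u_1^{a_1}\cdots u_r^{a_r},
$$
where $h$ is chosen so that $t^a$ has coefficient $1$ on the right.
\end{Lemma}

\begin{proof}
Let $\eps:=\eps_{i_1}(S)$ and $S':=\tilde e_{i_1}^{\max}S$. As $S$ is a
quotient of $L(i_1)^{\circ\eps}\circ S'$, we have
$\CH_\bi S\leq u_1^\eps\CH_\bi S'$ up to a power of $q$. So $\CH_\bi S'\neq0$,
and all of its exponents have first entry $0$. The exponents of $\CH_\bi S$
with the largest first entry are obtained from these by adding $\eps e_1$. Now
use induction on $r$.
\end{proof}

Thus $a^+(S)$ is a string parameter. In particular the bijection of
Corollary~\ref{same} preserves labels in $B(\infty)$.

We call an irreducible module $L$ {\em sharp} if the following holds for every
$\bi$ with $N_\bi(L)\neq\varnothing$ and every $b\in N_\bi(L)$:
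\begin{equation}\label{sharp}
\omega(a^+(L),b)>0\ \text{ if }b\neq a^+(L),\qquad
\omega(b,a^-(L))>0\ \text{ if }b\neq a^-(L).
\end{equation}
By Corollary~\ref{same}, this depends only on the label of $L$. For example, in
type $\mathrm{A}_1^{(1)}$ the one-dimensional module with word $01$ is not
sharp: take $\bi=(0,1,0,1)$ and $b=(0,0,1,1)$.

\begin{Theorem}\label{ineq}
If $L^{\circ n}$ is irreducible for all $n$, then $L$ is sharp.
\end{Theorem}

\begin{proof}
Put $a:=a^+(L)$. By left-right symmetry and convexity, it suffices to show that
$\omega(a,b)>0$ whenever $b\neq a$ is an exponent of $\CH_\bi L$. Let
$c:=(n-1)a+b$. The coefficient of $t^c$ in $(\CH_\bi L)^n$ is invariant under
$q\mapsto q^{-1}$ and is a sum of at least $n$ powers of $q$. So at least $n/2$
of these powers have exponent $\leq0$.

On the other hand, $(\CH_\bi L)^n$ is the character of a self-dual irreducible
module. So it is at most $q^hu_1^{na_1}\cdots u_r^{na_r}$ by
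Lemma~\ref{string}. A term in the expansion of this product is a choice of one
$t^{e_l}$ from each factor. Call a factor $u_k$ {\em displaced} if the choice
has $l>k$. For a term proportional to $t^c$, the vectors $e_l-e_k$ of the
displaced factors sum to $b-a$. So there are at most $\sum_kk(b_k-a_k)$
displaced factors, a bound independent of $n$.

For a displaced factor $u_k$, let $s$ be the number of factors $u_k$ to its
left. We have $\omega(e_j,e_l-e_k)=0$ for $j<k$, and
$\omega(e_k,e_l-e_k)=2d_{i_k}$. So the displacement changes the exponent of $q$
by $2d_{i_k}s-\frac n2\omega(a,e_l-e_k)+O(1)$. Summing over the displaced
factors, the term has exponent
$$
-\frac n2\,\omega(a,b)+\sum2d_{i_k}s+O(1),
$$
where $O(1)$ is bounded independently of $n$ and of the term. If
$\omega(a,b)\leq0$, then all the numbers $s$ are bounded in any term of
exponent $\leq0$. So the number of such terms is bounded, which contradicts the
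first paragraph for large $n$.
\end{proof}

\subsection{The quantum Frobenius}
For $m\geq1$ put $n_i:=m/\gcd(m,d_i)$. Call $m$ {\em admissible} if
$n_i\geq1-c_{i,j}$ for all $i\neq j$, and either $m$ is odd or all $n_i$ are
even. Let $\zeta\in\C$ be a primitive $m$th root of unity in the first case and
a primitive $2m$th root in the second. Then $\zeta^{d_in_i^2}=1$ for all $i$.
Let $\f_\zeta$ be the specialization of $\f$ at $q=\zeta$, and define $\n^*$
like $\n$ from the Cartan matrix
\begin{equation}\label{dual}
c^*_{i,j}:=c_{i,j}n_j/n_i.
\end{equation}

\begin{Theorem}[Lusztig]\label{frob}
For admissible $m$ there is a homomorphism $U(\n^*)\to\f_\zeta$ with
$\theta_i^k/k!\mapsto\theta_i^{(n_ik)}$.
\end{Theorem}

\begin{proof}
This is \cite[Theorem 35.1.8]{L}; the parameters $v_i^*$ there are equal to
$1$ by our choice of $\zeta$. That theorem assumes that the Dynkin diagram has
no odd cycles. We only need it for subdiagrams with at most two vertices,
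since each relation to be checked involves at most two indices.
\end{proof}

For a finite dimensional module $V$, let $V^\Fr$ be the pullback of
$[V]|_{q=\zeta}$ to $U(\n^*)$. It records the values at $q=\zeta$ of the
coefficients of $t^b$ in $\CH_\bi V$ for those $b$ which are {\em divisible},
meaning that $n_{i_k}$ divides $b_k$ for all $k$.

\begin{Lemma}\label{dilate}
Let $L$ be irreducible and $\ell$ be a sufficiently large prime. There is an
irreducible module $L_\ell$ such that $N_\bi(L_\ell)=\ell N_\bi(L)$ and
$\CH_\bi L_\ell\leq(\CH_\bi L)^\ell$ for all $\bi$.
\end{Lemma}

\begin{proof}
Fix one sequence for which $a:=a^+(L)$ is defined. Let $L_\ell$ be the
composition factor of $L^{\circ\ell}$ on which $1_{\ell a}$ is non-zero. The
inequality follows on comparing coefficients of $t^{\ell a}$ to fix the degree
shift, and it gives $N_\bi(L_\ell)\subseteq\ell N_\bi(L)$.

Now take $m=\ell$, so that $n_i=\ell$ and $\n^*=\n$. The functional
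$f:=L_\ell^\Fr$ on $U(\n)$ satisfies $\ell N_\bi(f)\subseteq N_\bi(L_\ell)$ for
all $\bi$. For the fixed sequence its lexicographic leading point is $a$. By
Corollary~\ref{contain}, $[L]$ occurs in $f$, and so
$N_\bi(L)\subseteq N_\bi(f)$ for all $\bi$.
\end{proof}

\section{Unfurling}

Throughout this section $\k=\F_p$. We show that every sharp module is the
degeneration of an ungraded module on which $\mathbf{p}$ is invertible.

\subsection{The unfurled algebra}
The roots of $Q_{i,j}(u,1)$ are non-zero, so they are roots of unity. Choose an
admissible $m$, prime to $p$, such that they are all $d_i$th powers of elements
of the group $\Gamma$ of $m$th roots of unity in $\k$. Any sufficiently
divisible $m$ prime to $p$ will do. Let
$$
\tilde I:=\{(i,\sigma^{d_i})\:|\:i\in I,\ \sigma\in\Gamma\}.
$$
The group $\Gamma$ acts on $\tilde I$ by $\sigma(i,c)=(i,\sigma^{d_i}c)$. The
orbits are the fibers over $I$, and the fiber over $i$ has $n_i$ elements. By
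homogeneity, if $(j,c')\in\tilde I$ and $Q_{i,j}(c,c')=0$ then
$(i,c)\in\tilde I$.

An ungraded module $X$ {\em has spectrum in $\tilde I$} if $(\nu_k,c)\in\tilde
I$ for every eigenvalue $c$ of $x_k$ on every $1_\nu X$. Then $\mathbf{p}$ is
invertible on $X$, and the simultaneous generalized eigenspaces of the $x_k$
on the $1_\nu X$ are indexed by words in $\tilde I$.

\begin{Lemma}\label{unfurl}
There is a KLR algebra $\tilde H$ with index set $\tilde I$ and the following
properties.
\begin{itemize}
\item[(1)] The Cartan integer $\tilde c_{(i,c),(j,c')}$ is zero if $i=j$ and
$c\neq c'$. If $i\neq j$, it is minus the multiplicity of $c$ as a root of
$Q_{i,j}(u,c')$.
\item[(2)] The irreducible $\tilde H$-modules correspond bijectively to the
irreducible ungraded $H$-modules with spectrum in $\tilde I$, in such a way
that word spaces correspond to generalized eigenspaces.
\item[(3)] Every irreducible $\tilde H$-module has an affinization.
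\end{itemize}
\end{Lemma}

\begin{proof}
The method is that of \cite{We}, adapted to allow $p$ to divide $d_i$. Write
$d_i=d_i'\tilde d_i$, with $\tilde d_i$ a power of $p$ and $d_i'$ prime to $p$.
At the point $(i,c)$ use the formal coordinate $y$ defined by
$x=c(1+y)^{d_i'}$.

Let $i\neq j$, $g:=\gcd(d_i,d_j)$ and $\tilde g:=\gcd(\tilde d_i,\tilde d_j)$.
Up to a scalar, $Q_{i,j}(x,x')$ is a product of factors
$x^{d_j/g}-\lambda x'^{\,d_i/g}$ with $\lambda\neq0$. In our coordinates at
$(i,c)$ and $(j,c')$, a factor which vanishes at $(c,c')$ is a scalar multiple
of
$$
(1+y^{\tilde d_j/\tilde g})^{N}-(1+y'^{\,\tilde d_i/\tilde g})^{N},
\qquad N:=\operatorname{lcm}(d_i',d_j').
$$
Since $N$ is prime to $p$, it follows that $Q_{i,j}$ is a unit of $\k[[y,y']]$
times
\begin{equation}\label{newq}
\big(y^{\tilde d_j/\tilde g}-y'^{\,\tilde d_i/\tilde g}\big)^e,
\end{equation}
where $e$ is the number of vanishing factors. Fix a total order on $I$. Define
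$\tilde H$ using the symmetrizers $\tilde d_i$, the parameters (\ref{newq}) for
$i<j$, and the parameter $1$ for distinct points in one fiber. Then (1) holds.
The parameters are invariant under the translation $y\mapsto y+z^{\tilde d_i}$,
and twisting by this translation proves (3).

For (2), fix a weight for $\tilde H$. It is a multiset in $\tilde I$, so it
determines a central character of some $H_\alpha$. Complete $H_\alpha$ and its
faithful polynomial representation \cite[\S3.2]{R} at this central character.
The representation becomes a sum of copies of $\k[[y_1,\dots,y_n]]$ indexed by
words in $\tilde I$. The completed algebra is generated by the projections, the
power series, and one operator for each word and each pair of adjacent letters
$(i,c),(j,c')$ in it. If the letters are equal, this is a divided difference.
If $i=j$ and $c\neq c'$, we may take it to be the transposition of variables,
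because $x_k-x_{k+1}$ is a unit. If $i\neq j$, it is the transposition
multiplied by $Q_{i,j}$ or by $1$, according to the order of $i$ and $j$. Up to
units, these are the operators that generate the completion of $\tilde H$ at
its graded central character. So the two completions are isomorphic, which
gives (2).
\end{proof}

We identify the two kinds of irreducible modules in (2). Let $K$ be the
complexified Grothendieck ring of $\tilde H$ at $q=1$, a polynomial ring. For
$\sigma\in\Gamma$, twisting by the automorphism $h\mapsto\sqrt\sigma^{\,\deg
h}h$ of $H$ permutes the irreducible modules with spectrum in $\tilde I$, and
acts on their words letter by letter. This defines an action of $\Gamma$ on
$K$ by ring automorphisms, and on the crystal of $\tilde H$ by diagram
automorphisms. We call a fixed irreducible module {\em invariant}.

Given a sequence $\bi$ in $I$, let $\tilde\bi$ be obtained by replacing each
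$i_k$ with a {\em block} listing the fiber over $i_k$. The group $\Gamma$
permutes the positions in each block. Let $\pi$ be the linear map which sums
the coordinates in each block. The letters in a block are mutually orthogonal,
so $\CH_{\tilde\bi}$ is $\Gamma$-equivariant on $K$. For irreducible $X$ we have
\begin{equation}\label{blocks}
N_\bi(X)=\pi N_{\tilde\bi}(X),\qquad
\tilde a(\sigma X)=\sigma\tilde a(X),\qquad \pi\tilde a(X)=a^+(X),
\end{equation}
where $\tilde a(X)$ is the lexicographic leading point of $N_{\tilde\bi}(X)$,
assumed non-empty. The last two formulae follow from Lemma~\ref{string} one
block at a time, because $\tilde e_j$ does not change $\eps_{j'}$ when $j$ and
$j'$ are orthogonal.

\subsection{Invariant modules}

\begin{Theorem}\label{lift}
For every irreducible $H_\alpha$-module $S$, there is an invariant module $X$
over $H_{m\alpha}$ with $N_\bi(X)\subseteq mN_\bi(S)$ for all $\bi$.
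\end{Theorem}

\begin{proof}
Write $m\alpha=\sum_in_i\gamma_i\alpha_i$, and let $U$ be the weight space of
$U(\n^*)$ of weight $(\gamma_i)_{i\in I}$.

Let $X$ be an invariant module over $H_{m\alpha}$, with leading point $b$ for
some $\bi$ and some order. The multiset of eigenvalues on the $k$th block of
$1_bX$ is $\Gamma$-stable, so it is a multiple of the fiber over $i_k$. Hence
$b$ is divisible, and by Theorem~\ref{lead} it determines $X$ among the
invariant modules. By the same theorem, the coefficient of $t^b$ in
$\CH_\bi X_0$ is a power of $q$, so it survives in $X_0^\Fr$. Taking $\bi$ to
contain all words of weight $m\alpha$ as subsequences, we see that the
functionals $X_0^\Fr\in U^*$ are linearly independent.

Next we count them. By Lemma~\ref{unfurl}(1), the sum of
$\tilde c_{(i,c),(j,c')}$ over the fiber of $i$ is $c_{i,j}$. By
$\Gamma$-invariance, its sum over the fiber of $j$ is therefore the number
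$c^*_{i,j}$ from (\ref{dual}). So \cite[Theorem 5.1]{K2} embeds the crystal
$B(\infty)$ for $(c^*_{i,j})$ into the crystal of $\tilde H$, with $\tilde f_i$
acting as the product of the crystal operators over the fiber of $i$. The image
consists of invariant modules. Hence there are at least $\dim U$ invariant
modules over $H_{m\alpha}$, and the $X_0^\Fr$ form a basis of $U^*$.

Finally, $f:=(S^{\circ m})^\Fr$ is non-zero, because a leading point of
$S^{\circ m}$ is divisible and its coefficient is a power of $q$. Choose $X$
such that $X_0^\Fr$ occurs in $f$. For every $\bi$ and every order, the largest
leading point among the invariant modules occurring in $f$ cannot cancel. So it
lies in $N_\bi(S^{\circ m})=mN_\bi(S)$. The inclusion follows as in the proof
of Corollary~\ref{contain}.
\end{proof}

\subsection{Powers of sharp modules}

\begin{Theorem}\label{minimal}
Let $L$ be a sharp $H_\alpha$-module and $n\geq1$. Then $L^{\circ n}$ is
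irreducible. It is the only irreducible $H_{n\alpha}$-module $S$ such that
$N_\bj(S)\subseteq nN_\bj(L)$ for all sequences $\bj$.
\end{Theorem}

\begin{proof}
Fix $\bi$ with $N_\bi(L)\neq\varnothing$ and put $a:=a^+(L)$. It suffices to
show that $na\in N_\bi(S)$ for every $S$ as in the statement. Indeed $S$ is
then unique by Theorem~\ref{lead}. So it is the only composition factor of
$L^{\circ n}$, and it occurs once because $t^{na}$ has coefficient $1$ in
$(\CH_\bi L)^n$.

Suppose that $na\notin N_\bi(S)$. Let $X$ be given by Theorem~\ref{lift} for
$S$, and put $\gamma:=mn\alpha$. Let $A:=L_\ell$ be as in Lemma~\ref{dilate},
and let $\rho,\rho'$ be as in Lemma~\ref{degsum}. We estimate their degrees as
$\ell\to\infty$.

The module $A\circ X_0$ is generated by the subspaces
$1_{\ell a}A\otimes1_\nu X_0$ for the finitely many words $\nu$ of weight
$\gamma$. Choose $\nu$ such that $\rho$ is non-zero on this subspace. Let $\bj$
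be $\bi$ followed by $\nu$. Extend $a$ by zeros, so that it is still $a^+(L)$
for $\bj$, and let $c$ have entries $0$ on $\bi$ and $1$ on $\nu$. Our subspace
is a submodule of $1_{\ell a+c}(A\circ X_0)$ for the nil Hecke algebra
$\NH_{\ell a+c}$. Its graded dimension divided by $[\ell a]^!$ is
$\DIM1_\nu X_0$, which does not depend on $\ell$. So, up to $O(1)$, $\deg\rho$
is at most the largest exponent of $q$ in the coefficient of $t^{\ell a+c}$ in
\begin{equation}\label{target}
q^{-\ell\alpha\cdot\gamma/2}\,(\CH_\bj X_0)(\CH_\bj L)^\ell.
\end{equation}
Here we used (\ref{mult}) and Lemma~\ref{dilate}.

A contribution to this coefficient comes from exponents $b_0$ of $\CH_\bj X_0$
and $b_1,\dots,b_\ell$ of $\CH_\bj L$ with sum $\ell a+c$. As
$\omega(a,c)=\alpha\cdot\gamma$, we have
$$
\sum_{s=1}^\ell\omega(a,b_s)=\alpha\cdot\gamma-\omega(a,b_0).
$$
By (\ref{sharp}), each summand with $b_s\neq a$ is a positive integer. So the
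number of such $s$ is bounded. Hence the exponent of $q$ in the contribution
to (\ref{target}) is
$$
-\frac\ell2\,\alpha\cdot\gamma-\frac\ell2\,\omega(a,b_0)
+\sum_{s=1}^\ell\frac{2s-\ell}2\,\omega(a,b_s)+O(1)
\ \leq\ -\ell\,\omega(a,b_0)+O(1).
$$
Now $N_\bj(S)$ lies in $nN_\bj(L)$ and does not contain $na$. So
$\omega(a,\cdot)$ is positive on it by (\ref{sharp}). Since
$b_0\in mN_\bj(S)$, we get $\omega(a,b_0)\geq1$. Thus
$\deg\rho\leq-\ell+O(1)$.

By Lemma~\ref{dilate}, the vertex $\ell a^-(L)$ also belongs to $N_\bi(A)$. So
the left-right symmetric argument applies to $\rho'$, with $\nu$ placed before
$\bi$. It gives $\deg\rho'\leq-\ell\,\omega(b_0,a^-(L))+O(1)$ for some
$b_0\in mnN_\bj(L)$. By (\ref{sharp}), $\deg\rho'$ is therefore bounded above.
So $\deg\rho+\deg\rho'<0$ for large $\ell$, contradicting Lemma~\ref{degsum}.
\end{proof}

\subsection{Extracting an $m$th root}\label{ssroot}
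We need the determinantial modules of $\tilde H$. For a reduced expression
$s_{j_1}\cdots s_{j_N}$ in its Weyl group, put
$$
M_k:=M(s_{j_1}\cdots s_{j_k}\Lambda_{j_k},\Lambda_{j_k})\qquad(1\leq k\leq N),
$$
where $\Lambda_j$ is a fundamental weight. By \cite[\S4]{KKOP1} and
\cite[Theorem 3.26]{KKOP2}, these modules are affreal and commute with each
other, so all of their products are irreducible. Also $M_1=L(j_1)$, and for
$k>1$ the module $\tilde e_{j_1}^{\max}M_k$ is the $(k-1)$th module for
$s_{j_2}\cdots s_{j_N}$. So for the sequence $\bj=(j_1,\dots,j_N)$, the last
non-zero entry of $a^+(M_k)$ is a $1$ in position $k$. In particular the
vectors $a^+(M_k)$ form a basis of $\Z^N$.

\begin{Lemma}\label{add}
Let $Z$ be irreducible with $N_\bj(Z)\neq\varnothing$, and let $T$ be an
irreducible quotient of $M_k\circ Z$. Then $a^+(T)=a^+(M_k)+a^+(Z)$.
\end{Lemma}

\begin{proof}
Put $j:=j_1$, $M':=\tilde e_j^{\max}M_k$, $Z':=\tilde e_j^{\max}Z$ and
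$\eps:=\eps_j(M_k)+\eps_j(Z)$. Since $M_k$ commutes with $M_1=L(j)$, the module
$T$ is a quotient of $L(j)^{\circ\eps}\circ M'\circ Z'$. No word of
$M'\circ Z'$ begins with $j$. Hence $\eps_j(T)=\eps$, and $\tilde e_j^{\max}T$
is a quotient of $M'\circ Z'$. If $k=1$ then $M'$ is trivial, and otherwise we
use induction on $k$.
\end{proof}

\begin{Theorem}\label{root}
Let $L$ be a sharp $H_\alpha$-module. There is an irreducible ungraded
$H_\alpha$-module $Y$ with spectrum in $\tilde I$ such that
$N_\bi(Y)\subseteq N_\bi(L)$ for all $\bi$.
\end{Theorem}

\begin{proof}
Let $X$ be given by Theorem~\ref{lift} for $L$. All composition factors of
$X_0$ are isomorphic to $L^{\circ m}$ by Theorem~\ref{minimal}, and there is
only one of them by Theorem~\ref{lead}. So $X_0\cong L^{\circ m}$. The
$\tilde H$-module $X$ is real: otherwise, on degenerating the composition
factors of $X\circ X$, we would write the class of the irreducible module
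$L^{\circ2m}$ as a sum of classes of two non-zero modules. By
Lemma~\ref{unfurl}(3), $X$ is affreal.

We first choose $\bi$ such that $\tilde\bi$ is a reduced expression and
$N_{\tilde\bi}(X)\neq\varnothing$. Recall from \cite[\S3.2]{K1} that the set
of elements $\tilde f_{j_1}^{b_1}\cdots\tilde f_{j_N}^{b_N}1$ of the crystal,
for a reduced expression of $w$, depends only on $w$, and that it is stable
under $\tilde f_j$ if $s_jw<w$. Start with any $\bi$ for which
$N_\bi(X)\neq\varnothing$, and read the blocks of $\tilde\bi$ from right to
left. The product $w$ of the blocks kept so far is fixed by $\Gamma$. So the
reflections in the next block either all lengthen $w$ or all shorten it. Keep
the block in the first case and discard it in the second. The resulting
sequence has the required properties.

Let $M_1,\dots,M_N$ be the determinantial modules for this $\tilde\bi$. They
are permuted by $\Gamma$, since in the definition of $M_k$ the product of
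reflections may be continued to the end of the block containing $k$. By
Theorem~\ref{rmat}(2) we can fix $n$ such that each
$T_k:=M_k\nabla X^{\circ n}$ commutes with $X$. By Lemma~\ref{add},
\begin{equation}\label{tk}
\tilde a(T_k)=\tilde a(M_k)+n\tilde a(X).
\end{equation}
It follows from (\ref{blocks}) and Theorem~\ref{lead} that $\Gamma$ permutes
the $T_k$.

We claim that all products of $T_1,\dots,T_N$ and $X$ are irreducible. Let $Z$
and $Z'$ be products of the $M_k$, possibly empty, and suppose that
$T=Z\nabla X^{\circ e}$ and $T'=Z'\nabla X^{\circ e'}$ commute with $X$. Then
$T\circ T'$ is a quotient of
$Z\circ X^{\circ e}\circ T'\cong Z\circ T'\circ X^{\circ e}$, hence of
$Z\circ Z'\circ X^{\circ(e+e')}$. The same is true of $T'\circ T$, because $Z$
and $Z'$ commute. Dualizing the second statement, we obtain
$$
Z\circ Z'\circ X^{\circ(e+e')}\twoheadrightarrow T\circ T'
\hookrightarrow X^{\circ(e+e')}\circ Z\circ Z'.
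$$
By Theorem~\ref{rmat}(1), $T\circ T'$ is irreducible. It is then equal to
$(Z\circ Z')\nabla X^{\circ(e+e')}$, and it commutes with $X$. The claim
follows by induction.

Let $G$ be the multiplicative group generated by $[T_1],\dots,[T_N]$ and $[X]$
in the fraction field of $K$. It is $\Gamma$-stable, and $\tilde a$ extends to
an equivariant homomorphism $G\to\Z^N$. This is surjective by (\ref{tk}). It is
injective by Theorem~\ref{lead}, since by the claim each element of $G$ is a
ratio of two irreducible classes. By (\ref{blocks}), the vector $\tilde a(X)$
is invariant and $\pi\tilde a(X)=ma^+(L)$. So
$\tilde a(X)=\sum_{\sigma\in\Gamma}\sigma h$ for any $h\in\Z^N$ with
$\pi h=a^+(L)$. We conclude that
$$
[X]=\prod_{\sigma\in\Gamma}\sigma(f)\qquad\text{for some }f\in G.
$$

Factor $f$ into irreducibles of the polynomial ring $K$, and replace each of
them by a fixed representative of its $\Gamma$-orbit up to scalars. This gives
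an element $y$ such that $\prod_\sigma\sigma(y)$ is a non-zero scalar multiple
of $[X]$. Distinct representatives contribute coprime factors to this product,
so none of them has a negative exponent in $y$. Hence $y\in K$. It is
homogeneous because it divides $[X]$, and its weight lies over $\alpha$.

Let $[Y]$ be any irreducible class occurring in $y$. For an arbitrary sequence
$\bi$ we have $\sum_\sigma\sigma N_{\tilde\bi}(y)=N_{\tilde\bi}(X)$. Applying
$\pi$ gives $m\,\pi N_{\tilde\bi}(y)=N_\bi(X)=mN_\bi(L)$. By
Corollary~\ref{contain} for $\tilde H$, we have
$N_{\tilde\bi}(Y)\subseteq N_{\tilde\bi}(y)$. So $N_\bi(Y)\subseteq N_\bi(L)$.
\end{proof}

\section{Root modules}

We return to an arbitrary algebraically closed field $\k$. In this section we
attach a root module to every sharp module and use it to prove the main result.

\subsection{Iterated self-extensions}
Let $L$ be a sharp $H_\alpha$-module. Let $H(L)$ be the quotient of $H_\alpha$
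by the ideal generated by the idempotents $1_b$, for all sequences $\bi$ and
all $b\notin N_\bi(L)$. An $H_\alpha$-module $V$ factors through $H(L)$ exactly
when $N_\bi(V)\subseteq N_\bi(L)$ for all $\bi$. The uniqueness statement in
Theorem~\ref{minimal} concerns only polytopes, so by Corollary~\ref{same} it
holds over $\k$. Hence $L$ is the only irreducible graded $H(L)$-module.

Define the {\em root module} $\Delta(L)$ to be the projective cover of $L$ over
$H(L)$. Its non-zero finite dimensional quotients are the iterated
self-extensions of $L$ with irreducible head, and it is their inverse limit.
Put
$$
E(L):=\END_{H_\alpha}(\Delta(L))^{\operatorname{op}}.
$$
For a cuspidal module in finite type, $\Delta(L)$ is the root module of
\cite[\S3.1]{BKM}, and $E(L)\cong\k[x]$.

\begin{Theorem}\label{endo}
Let $L$ be sharp.
\begin{itemize}
\item[(1)] The algebra $E(L)$ is a quotient of a polynomial algebra on finitely
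many generators of positive even degrees.
\item[(2)] The module $\Delta(L)$ is free over $E(L)$ of rank $\dim L$, and
$H(L)\cong\END_{E(L)}(\Delta(L))$.
\item[(3)] The image of $\mathbf{p}$ in $E(L)$ is not nilpotent.
\end{itemize}
\end{Theorem}

\begin{proof}
Fix $\bi$ with $N_\bi(L)\neq\varnothing$, put $a:=a^+(L)$, and let $e$ be a
homogeneous primitive idempotent of $\NH_a$. By Theorem~\ref{lead} we have
$\dim eL=1$. So $\Delta(L)\cong H(L)e$ and $E(L)\cong eH(L)e$. By
Lemma~\ref{convex} this is a quotient of $e\NH_ae$, a tensor product of rings
of symmetric polynomials. This proves (1). As $L$ is the only irreducible
$H(L)$-module, $H(L)$ is a sum of $\dim L$ shifted copies of $\Delta(L)$. So it
is a graded matrix algebra over $E(L)$, which gives (2).

For (3), let $\mathcal O\subseteq\k$ be the subring generated by the
coefficients of the $Q_{i,j}$ and the inverses of the $t_{i,j}$. The
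presentation of $H(L)$ makes sense over $\mathcal O$. Let $B$ be the resulting
$\mathcal O$-algebra with $\mathbf{p}$ inverted. If $\mathbf{p}$ is nilpotent
in $E(L)$, then $B\otimes_{\mathcal O}\k=0$ by (2). So some non-zero
$f\in\mathcal O$ kills $1\in B$. As $\mathcal O$ is a finitely generated
domain, there is a homomorphism $\mathcal O\to\F_p$, for some prime $p$, which
does not kill $f$. Then $B\otimes_{\mathcal O}\F_p=0$.

However, this homomorphism defines a KLR algebra over $\F_p$. By
Corollary~\ref{same}, that algebra has a sharp module with the same polytopes
as $L$. The module $Y$ from Theorem~\ref{root} is then a non-zero
$B\otimes_{\mathcal O}\F_p$-module, a contradiction.
\end{proof}

\subsection{Affreal modules}

\begin{Theorem}\label{main}
Let $L$ be an irreducible module over any KLR algebra over an algebraically
closed field. The following are equivalent:
\begin{itemize}
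\item[(1)] $L$ is real and admits an affinization;
\item[(2)] $L^{\circ n}$ is irreducible for all $n\geq1$;
\item[(3)] $L$ is sharp.
\end{itemize}
When they hold, the affinization can be chosen with $\deg z=2$.
\end{Theorem}

\begin{proof}
Theorem~\ref{rmat}(2) shows that (1) implies (2), and Theorem~\ref{ineq} shows
that (2) implies (3).

Assume (3). By Theorem~\ref{minimal} and Corollary~\ref{same}, there is only
one irreducible module whose polytopes lie inside those of $L\circ L$. It
occurs once in $L\circ L$, as we see from a leading coefficient. So $L$ is
real. By Theorem~\ref{endo} and the Nullstellensatz, there is an algebra
homomorphism $\chi:E(L)\to\k$ with $\chi(\mathbf{p})\neq0$. Define a graded
homomorphism $E(L)\to\k[z]$, with $\deg z=2$, by sending a homogeneous element
$f$ to $\chi(f)z^{\deg f/2}$. Set
$$
\widehat L:=\Delta(L)\otimes_{E(L)}\k[z].
$$
This is free over $\k[z]$ of rank $\dim L$, and $\mathbf{p}\widehat L\neq0$.
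The quotient $\widehat L/z\widehat L$ is an $H(L)$-module of dimension
$\dim L$, so it is isomorphic to $L$. Thus $\widehat L$ is an affinization.
\end{proof}

\begin{Corollary}\label{indep}
Fix a Cartan datum. The set of elements of $B(\infty)$ which label affreal
modules is independent of $\k$ and of the parameters $Q_{i,j}$. So are the
graded characters of these modules.
\end{Corollary}

\begin{proof}
Sharpness depends only on the label, which proves the first statement. Let $L$
be sharp, and expand $[L]$ in the basis given by a second KLR algebra. By
Corollary~\ref{contain}, every module that occurs has its polytopes inside
those of $L$. So it is the module $L^\dagger$ of Corollary~\ref{same}.
Comparing leading coefficients gives $[L]=[L^\dagger]$.
\end{proof}

\begin{Remark}\rm
Irreducible modules over KLR algebras are absolutely irreducible \cite{KL1}. So
over an arbitrary field conditions (2) and (3) of Theorem~\ref{main} are still
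equivalent, and they produce an affinization after a finite extension of
scalars.
\end{Remark}

\end{document}
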